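\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\begin{document}
\title{Open Sets of Area-Rigid Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Riemannian metric is area-rigid if no other metric has areas and scalar curvature that are everywhere at least as large. We prove that in dimension at least six, every metric that is $C^2$-close to a K\"ahler metric of positive Ricci curvature is area-rigid. The same holds near every simply connected compact symmetric space of non-zero Euler characteristic. Thus area-rigidity is stable near these models and does not depend on their special holonomy. If the symmetric space has no Hermitian factor, the nearby metrics are also rigid with respect to spin maps of non-zero degree.
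\end{abstract}
\maketitle

\section{Introduction}

Let $g$ be a metric of positive scalar curvature $\kappa$ on a compact connected manifold $M$. We call $g$ \emph{area-rigid} if it is the only smooth metric $\bar g$ on $M$ such that
\begin{equation}\label{competitor}
|v\wedge w|_{\bar g}\ge|v\wedge w|_g\quad\text{for all $v,w\in T_xM$, $x\in M$,}\qquad\text{and}\qquad\bar\kappa\ge\kappa .
\end{equation}
In particular, such a metric is area-extremal. Gromov asked which manifolds carry extremal metrics and what these metrics look like (\cite{G1}, section $5\frac49$; see also \cite{G2}).

The first examples were the round spheres (Llarull \cite{Ll}) and the Hermitian symmetric spaces (Min-Oo \cite{M}). Goette and Semmelmann added the K\"ahler metrics of positive Ricci curvature \cite{GS1}, and the metrics of non-negative curvature operator on manifolds with $\chi(M)\ne0$ \cite{GS2}. Goette treated connections with parallel torsion \cite{Go}. In dimension four, Bettiol and Goodman obtained results under conditions on the sectional curvature, which cover metrics near the Fubini-Study metric on $\C P^2$ \cite{BeG}. More recent work concerns products of convex hypersurfaces (\cite{LZ}, \cite{FSS}), stable systoles (\cite{CHZ}, \cite{Ts}), and the removal of the spin condition for distance-nonincreasing maps to spheres \cite{WWXZ}.

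The spinorial proofs of area-rigidity end with a parallel twisted spinor. Accordingly, the examples in higher dimensions have reduced holonomy, or satisfy a curvature condition that severely restricts the topology. Except on spherical space forms, we know of no earlier example of an open set of area-rigid metrics in dimension at least six. It is therefore natural to wonder whether area-rigidity is a special property of these geometries. We show that it is not.

\begin{theorem}\label{thmK}
Let $(M,g_0)$ be a compact connected K\"ahler manifold of complex dimension $m\ge3$ with positive Ricci curvature. Then there exists $\eps>0$ such that every Riemannian metric $g$ on $M$ with $\|g-g_0\|_{C^2}<\eps$ is area-rigid.
\end{theorem}

\begin{theorem}\label{thmS}
The same conclusion holds if $(M,g_0)$ is a simply connected compact symmetric space with $\chi(M)\neq0$ and $\dim M\ge6$.
\end{theorem}

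Only $g$ is assumed to be close to $g_0$. The competing metric $\bar g$ in \eqref{competitor} is arbitrary, and $g$ need not be compatible with any additional structure.

Every Fano manifold has a K\"ahler metric of positive Ricci curvature \cite{Y}. A generic metric has invertible curvature operator at some point, and it has no isometries \cite{E}. Hence we obtain

\begin{corollary}
On every Fano manifold of complex dimension $m\ge3$, the set of area-rigid metrics has non-empty interior. In particular, there are area-rigid metrics with holonomy group $SO(2m)$ and trivial isometry group.
\end{corollary}

Gromov also proposed to compare $g$ with metrics on other manifolds. At the end of section~3 of \cite{GS1}, Goette and Semmelmann ask whether positively curved metrics that are extremal in this stronger sense always occur in infinite-dimensional families. For maps between manifolds of equal dimension, we find a whole neighborhood in the following cases. Recall that $f\colon N\to M$ is a \emph{spin map} if $w_2(N)=f^*w_2(M)$.

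\begin{theorem}\label{thmN}
Let $(M,g_0)$ be as in Theorem \ref{thmS}, without Hermitian symmetric factors, and let $g$ be sufficiently $C^2$-close to $g_0$. Let $(N,\bar g)$ be compact, connected and oriented, with $\dim N=\dim M$. If $f\colon(N,\bar g)\to(M,g)$ is a smooth area-nonincreasing spin map of non-zero degree, and if $\bar\kappa\ge\kappa\circ f$, then $f$ is an isometry.
\end{theorem}

This applies for example to quaternionic Grassmannians and to the Cayley plane.

\begin{remark}
We do not determine which manifolds carry area-rigid metrics; our examples live on manifolds that were known to carry some. We also do not know whether Theorems \ref{thmK} and \ref{thmS} extend to maps in the remaining cases. Our method does not apply in dimension four, see Remark \ref{remdim}.
\end{remark}

These results do not follow from those for $g_0$ by continuity. The estimate for $g_0$ is sharp, so it leaves no room for errors. Moreover, \eqref{competitor} gives no bound for $\bar g$, not even from below: one direction may be shrunk arbitrarily if all others are expanded. The objects that \eqref{competitor} does control are the differential forms of degree at least two. Our proof uses only such forms, and it has two steps.

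First, we construct a Bochner-Lichnerowicz-Weitzenb\"ock formula (BLW-formula) that is sharp for $g$. To this end, we add exact terms $d(\beta\wedge\sigma(\psi))$ to the usual formula. Here $\sigma(\psi)$ is a form that is quadratic in the spinor $\psi$, and $\beta$ is a fixed form of degree at least two. In the K\"ahler case, Hermitian quadratic forms do not suffice, and we also use complex bilinear ones. Modifying a Dirac operator by a form is a classical device (\cite{Bi}, \cite{Go}), and so is the detection of intrinsic torsion by exterior derivatives \cite{CS}.

Second, the new formula is sharp on one spinor only, whereas the model has a space of parallel spinors of real dimension at least two. The other directions give an error of the wrong sign. We absorb it using a Poincar\'e inequality whose constant is independent of $\bar g$. Its mixed $L^1$-$L^2$ form is modeled on the geometric rigidity estimates of \cite{FJM} and \cite{CDM}.

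The paper is organized as follows. Section \ref{secmodel} gives a quantitative version of the estimates of \cite{GS1} and \cite{GS2}. Section \ref{secforms} contains the algebra of the forms $\sigma$, and in section \ref{secBLW} we derive the BLW-formula for $g$. In section \ref{secPoincare} we prove the Poincar\'e inequality and Theorems \ref{thmK} and \ref{thmS}. The last section treats maps.

\section{The Estimate for the Model Metrics}\label{secmodel}

In this section, we introduce the twisted spinor bundles that we need, and we bound their curvature terms from below. We write $n=\dim M=2m\ge6$. Throughout, $C$ and $c_0$ denote positive constants that depend only on $(M,g_0)$ and may change from line to line.

We start with linear algebra. A non-negative symmetric endomorphism $b$ of a Euclidean $n$-space is called \emph{admissible} if its eigenvalues satisfy $\mu_i\mu_j\le1$ for $i\ne j$. Its \emph{defect} is
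$$\delta=1-\det b .$$

\begin{lemma}\label{linalg}
Let $b$ be admissible. Then $0\le\delta\le1$, and $\delta=0$ only if $b=1$. Every form $\beta$ of degree at least two satisfies
\begin{equation}\label{forms}
|b^*\beta|\le|\beta|\qquad\text{and}\qquad|b^*\beta-\beta|\le2\delta\,|\beta| .
\end{equation}
Let $w_{ij}=w_{ji}\ge0$ for $i\neq j$, and put $r_i=\sum_{j\ne i}w_{ij}$ and $s=\sum_ir_i$. If $r_i\ge\theta$ and $s-2r_i\ge\theta$ for all $i$, then
\begin{equation}\label{gain}
\sum_{i<j}w_{ij}\,(1-\mu_i\mu_j)\ge\frac\theta n\,\delta .
\end{equation}
\end{lemma}

\begin{proof}
By continuity, we may assume that $b$ is invertible. Put $x_i=-\log\mu_i$ and $T=\sum_ix_i$, so that $\delta=1-e^{-T}$. Since $x_i+x_j\ge0$, at most one $x_i$ is negative, and every sum of at least two of them is non-negative. We claim that
$$|x_i|\le T\qquad\text{and}\qquad\sum_ir_ix_i\ge\frac\theta n\,T .$$
This is clear if no $x_i$ is negative. Otherwise, let $x_n=-y<0$, and write $x_i=y+u_i$ with $u_i\ge0$ for $i<n$. Then $T=\sum u_i+(n-2)y$ and $\sum r_ix_i=\sum r_iu_i+(s-2r_n)y$, and the claim follows.

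In particular, $T=0$ implies $b=1$. A sum of $p\ge2$ of the $x_i$ lies in $[0,T]$ if $p\ne n-1$, and in $[0,2T]$ if $p=n-1$. Hence the eigenvalues of $b^*$ on $p$-forms lie in $[1-2\delta,1]$, which is \eqref{forms}. If $T>0$, concavity gives $1-\mu_i\mu_j\ge\delta\,(x_i+x_j)/T$. Now \eqref{gain} follows from $\sum_{i<j}w_{ij}(x_i+x_j)=\sum_ir_ix_i$.
\end{proof}

We refer to the situations of Theorems \ref{thmK} and \ref{thmS} as case (K) and case (S). In both cases, $M$ is simply connected (\cite{Be}, Theorem 11.26), and
\begin{equation}\label{cone}
0<\Ric_0<\frac{\kappa_0}2\,g_0 .
\end{equation}
Let $S=S^+\oplus S^-$ be the locally defined complex spinor bundle. We write $c$ for Clifford multiplication by forms, and $c_i=c(e_i)$ for an orthonormal frame $e_1,\dots,e_n$. We twist $S$ with a locally defined bundle $E$ such that $\Sigma^\pm=S^\pm\otimes E$ exist globally.
\begin{itemize}
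\item[(K)] Let $E$ be a square root of the anticanonical bundle. Then $\Sigma=\Lambda^{0,*}$ and $\Sigma^+=\Lambda^{0,\mathrm{even}}$. We put $\psi_0=1$.
\item[(S)] Let $E=(S^+)^*$. Then $\Sigma^+=\End(S^+)$ consists of even forms, and $\Sigma^-=\Hom(S^+,S^-)$ of odd forms. We let $\psi_0$ be the identity, scaled to unit length.
\end{itemize}
If $F$ is the curvature of $E$, the twisted Dirac operator satisfies
\begin{equation}\label{BLW}
D^2=\nabla^*\nabla+\frac\kappa4+c(F),
\end{equation}
see \cite{LM}. Let $\cP$ be the space of $g_0$-parallel sections of $\Sigma$. We also regard $\cP$ as a trivial subbundle, and we write $\psi^\perp$ for the component of $\psi$ orthogonal to it. In case (K), Bochner's theorem shows that $\ker D=\cP=\C\psi_0$. In case (S), all harmonic forms are parallel, and the odd Betti numbers vanish because $\chi(M)\neq0$. So in both cases
\begin{equation}\label{index}
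\cP\subset\Sigma^+\qquad\text{and}\qquad\operatorname{ind}D=\dim_\C\cP .
\end{equation}
From now on, $\langle\cdot,\cdot\rangle$ denotes the real part of the Hermitian product $(\cdot,\cdot)$. The index $0$ refers to the metric $g_0$.

\begin{proposition}[cf.\ \cite{GS1}, \cite{GS2}]\label{model}
For admissible $b$, put $Z_0(b)=\frac{\kappa_0}4+c(b^*F_0)$. Then $Z_0(1)$ vanishes on $\cP$, and for all $\psi\in\Sigma$,
$$\langle Z_0(b)\psi,\psi\rangle\ge c_0\bigl(\delta|\psi|^2+|\psi^\perp|^2\bigr).$$
\end{proposition}

\begin{proof}
In case (K), write the Ricci form as $\sum_a\lambda_a\omega_a$, where $\lambda_a>0$ and the $\omega_a$ are the area forms of orthogonal complex lines. In case (S), write the curvature operator as $\sum_a\lambda_a\,\omega_a\otimes\omega_a$, where $\lambda_a>0$ and the $\omega_a$ form an orthonormal basis of the holonomy algebra. In both cases, $\sum\lambda_a=\kappa_0/2$. We claim that
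\begin{equation}\label{modelbound}
Z_0(b)\ge\frac14\sum_a\lambda_a\bigl(1-|b^*\omega_a|^2\bigr),\qquad\text{and}\qquad\ker Z_0(1)=\cP .
\end{equation}

In case (K), we have $c(b^*F_0)=\pm\frac i2\sum\lambda_a\,c(b^*\omega_a)$. Since $b^*\omega_a$ is decomposable, $c(b^*\omega_a)$ has norm $|b^*\omega_a|$. Hence $Z_0(b)\ge\frac12\sum\lambda_a(1-|b^*\omega_a|)$, which implies the inequality. The eigenvalues of $Z_0(1)$ on $\Lambda^{0,q}$ are the sums of $q$ of the $\lambda_a$, so the kernel is $\cP$.

In case (S), define commuting skew-adjoint operators by $A_a\psi=c(b^*\omega_a)\,\psi$ and $A'_a\psi=-\psi\,c(\omega_a)$. Then $c(b^*F_0)=-\frac12\sum\lambda_aA_aA_a'$. The Bianchi identity $\sum\lambda_a\,\omega_a\wedge\omega_a=0$ gives $\sum\lambda_aA_a^2=-\sum\lambda_a|b^*\omega_a|^2$ and $\sum\lambda_aA_a'^2=-\sum\lambda_a$. Therefore
$$Z_0(b)=-\frac14\sum_a\lambda_a(A_a+A_a')^2+\frac14\sum_a\lambda_a\bigl(1-|b^*\omega_a|^2\bigr).$$
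For $b=1$, the operator $A_a+A'_a$ is a multiple of the action of $\omega_a$ on $\Sigma$. This proves \eqref{modelbound}.

Now let $e_i$ be an eigenbasis of $b$, and put $w_{ij}=\sum_a\lambda_a\,\omega_a(e_i,e_j)^2$. Then $r_i=\Ric_0(e_i,e_i)$ and $s=\kappa_0$. By \eqref{gain}, \eqref{cone} and \eqref{modelbound},
$$Z_0(b)\ge\frac14\sum_{i<j}w_{ij}(1-\mu_i^2\mu_j^2)\ge c_0\delta .$$
On the other hand, \eqref{forms} and \eqref{modelbound} give $\langle Z_0(b)\psi,\psi\rangle\ge c_0|\psi^\perp|^2-C\delta|\psi|^2$. A suitable convex combination of these two bounds proves the proposition.
\end{proof}

\section{Differential Forms Quadratic in a Spinor}\label{secforms}

We now describe the exact terms that will be added to the BLW-formula. Two algebraic lemmas show that forms of degree at least two provide enough of them.

We write $\varphi\psi\in\Sym^2_\R\Sigma^+$ for the real symmetric product of two spinors. The assignment $\psi\psi\mapsto(\psi\otimes\bar\psi,\ \psi\otimes\psi)$ extends to an injective real linear map on $\Sym^2_\R\Sigma^+$. We identify $\bar S\cong S^*\cong S$ equivariantly, and we identify $\End(S)$ with $\Lambda^*\otimes\C$ by Clifford multiplication. This gives an injective natural map
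$$\sigma=(\sigma^h,\sigma^b)\colon\ \Sym^2_\R\Sigma^+\longrightarrow\Lambda^*\otimes\cF,\qquad\cF=\End(E)\oplus(E\otimes E),$$
with components $\sigma_p$ of degree $p$. Note that $\cF$ is globally defined. We use the following standard facts (\cite{Ch}, chapter III, and \cite{LM}).
\begin{itemize}
\item The action of $c_i$ on the first tensor factor corresponds to $e^i\wedge-\iota_{e_i}$.
\item Since the first factor lies in $S^+$, the form $\sigma_{n-p}$ is a non-zero constant multiple of $*\sigma_p$.
\item The Hermitian part $\sigma^h$ has even degree. If $E$ has rank one, then $\sigma^h_2$ is imaginary, and $\sigma^b_p=0$ unless $p\equiv m\bmod4$.
\end{itemize}

Let $\cF^*$ be the real dual of $\cF$, and put
$$\cW=\bigoplus_{p\le n-3}\Lambda^{n-1-p}\otimes\cF^* .$$
Thus $\cW$ consists of forms of degree at least two. For $\beta\in\Gamma(\cW)$, we abbreviate the real $(n-1)$-form $\sum_p\beta_{n-1-p}\wedge\sigma_p$ by $\beta\wedge\sigma$. We define symmetric real linear endomorphisms of $\Sigma^+$ by
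\begin{align*}
\langle H_i(\beta)\varphi,\psi\rangle\,dv&=\sum_p(-1)^{n-1-p}\,\beta_{n-1-p}\wedge e^i\wedge\sigma_p(\varphi\psi),\\
\langle G(d\beta)\varphi,\psi\rangle\,dv&=\sum_p d\beta_{n-1-p}\wedge\sigma_p(\varphi\psi).
\end{align*}
Here $d$ is coupled to the connection on $E$. For any metric on $M$ and any unitary connection on $E$, Stokes' theorem for $\beta\wedge\sigma(\psi\psi)$ reads
\begin{equation}\label{Stokes}
\int_M\Bigl(2\sum_i\langle H_i(\beta)\psi,\nabla_i\psi\rangle+\langle G(d\beta)\psi,\psi\rangle\Bigr)\,dv=0 .
\end{equation}

\begin{lemma}\label{onto}
In case (K), the map $\cW\to T^*M\otimes\Sigma^+$, $\beta\mapsto\sum_ie^i\otimes H_i(\beta)\psi_0$, is surjective.
\end{lemma}

\begin{proof}
Let $\eta=\sum e^i\otimes\eta_i$ be orthogonal to the image. This means that
\begin{equation}\label{closed}
\sum_ie^i\wedge\sigma_p(\psi_0\eta_i)=0\qquad\text{for }p\le n-3 .
\end{equation}
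By Hodge duality, $\sum_i\iota_{e_i}\sigma_p(\psi_0\eta_i)=0$ for $p\ge3$. Trivialize $E$ at the given point, and consider the two components of $2\sum_ic_i\,\sigma(\psi_0\eta_i)$,
\begin{equation}\label{Theta}
\Theta^h=\sum_i\bigl(c_i\eta_i\otimes\bar\psi_0+c_i\psi_0\otimes\bar\eta_i\bigr),\qquad
\Theta^b=\sum_i\bigl(c_i\eta_i\otimes\psi_0+c_i\psi_0\otimes\eta_i\bigr).
\end{equation}
As forms, they vanish in the degrees $2,\dots,n-2$. Hence each of them is the restriction to a half-spin module of Clifford multiplication by a form of degree at most one. This form is a multiple of $\sum_i\iota_{e_i}(\sigma_1+\sigma_2)(\psi_0\eta_i)$.

In particular, $\Theta^h=c(v)|_{S^+}$ for an imaginary vector $v$. By \eqref{Theta}, $\Theta^h$ maps $\Lambda^{0,2}$ into $\Lambda^{0,1}$. If $v\ne0$, then $c(v)$ does not, because $m\ge3$. So $\Theta^h=0$.

If $\Theta^b\ne0$, then $m\equiv1$ or $2\bmod4$, so $m\ge5$. Moreover, $\Theta^b$ is then given by a non-zero scalar or complex vector, so its rank is at least $2^{m-2}$. By \eqref{Theta}, its rank is at most $m+1<2^{m-2}$. So $\Theta^b=0$ as well.

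Let $s\in\Sigma^+$ be complex orthogonal to $\psi_0$, and put $\zeta_i=(\eta_i,s)$. Contracting the second factors in \eqref{Theta} with $s$ gives
$$\sum_i\bar\zeta_i\,c_i\psi_0=0=\sum_i\zeta_i\,c_i\psi_0 .$$
Non-zero real vectors act injectively, so $\zeta=0$. Hence $\eta_i=\xi_i\psi_0$ with $\xi_i\in\C$. Now \eqref{Theta} shows that both $\xi+\bar\xi$ and $\xi$ annihilate $\psi_0$, so $\xi=0$.
\end{proof}

\begin{remark}
The bilinear forms are essential here. With $\sigma^h$ alone, one only learns that $\bar\zeta$ annihilates the pure spinor $\psi_0$, which leaves an $m$-dimensional space of possibilities. The price is that $H_i(\beta)$ is not complex linear.
\end{remark}

For a function $Y\colon M\to\Sym^2_\R\cP$, we define, with respect to $g_0$,
$$LY=\bigl(d\,\sigma_p(Y)\bigr)_{p\le n-3}.$$

\begin{lemma}\label{elliptic}
The operator $L$ has injective symbol, and its kernel consists of the constant functions.
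\end{lemma}

\begin{proof}
Let $X\in\Sym^2_\R\cP$. Let $W$ be the space of all $\xi\in T_x^*M$ with $\xi\wedge\sigma_p(X)=0$ for all $p\le n-3$, and assume that $W\ne0$. We have to show that $X=0$. Clearly $\sigma_0(X)=0$. For $3\le p\le n-3$, Hodge duality gives $\iota_\xi\sigma_p(X)=0$ as well, so $\sigma_p(X)=0$.

Since $X$ is parallel, $W$ is invariant under holonomy. Because $\Ric_0>0$, we have $\dim W\ge2$. Hence $\sigma_1(X)=0$, and $\sigma_2(X)=0$ unless $\dim W=2$ and $\sigma_2(X)=\mathrm{vol}_W\otimes T$. In the latter case, the two components of $X$ are tensor products of the invertible operator $c(\mathrm{vol}_W)$ with the components of $T$. Their images lie in $\cP$. If $T\ne0$, then $\cP$ therefore contains $S^+\otimes e$ for some non-zero $e\in E$. So the holonomy algebra acts on $S^+$ by scalars. This is impossible, because $S^+$ is a faithful traceless representation of $\mathfrak{so}(n)$ and $M$ is not flat. Thus $\sigma(X)=0$, and $X=0$.

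Now write $Y=\sum Y_\alpha X_\alpha$ in a basis of $\Sym^2_\R\cP$. Then $|LY|^2=\sum a_{\alpha\alpha'}(dY_\alpha,dY_{\alpha'})$ with parallel bilinear forms $a_{\alpha\alpha'}$. Their skew parts do not contribute to $\int|LY|^2$, by Stokes' theorem. Their symmetric parts are $\sum_rA^r_{\alpha\alpha'}\,g_r$, where the $g_r$ are the metrics of the de Rham factors. Each matrix $A^r$ is positive definite by the first part of the proof. Hence $LY=0$ implies $dY=0$.
\end{proof}

\section{A BLW-Formula for Nearby Metrics}\label{secBLW}

Let $g$ be a metric with $\|g-g_0\|_{C^2}\le\eps$, where $\eps>0$ is small. In this section, we modify the Dirac operator and the spinor connection so that both annihilate $\psi_0$. The modification can be carried over to every competing metric.

Two metrics are related by a unique positive symmetric endomorphism that takes orthonormal frames of the first to orthonormal frames of the second. It identifies their spinor bundles and Clifford multiplications \cite{BG}. In this way, we transport $\Sigma$, $\psi_0$, $\cP$, $\sigma$ and $F_0$ from $g_0$ to $g$. In case (K), we keep the connection on $E$. In case (S), we use the connection induced by $g$. From now on, $\nabla$, $D$, $F$, $\kappa$ and $dv$ refer to $g$. Then
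$$|F-F_0|+|\kappa-\kappa_0|\le C\eps,\qquad\|\nabla\psi_0\|_{C^1}\le C\eps,$$
and $\nabla\psi_0=0$ in case (S).

\begin{lemma}\label{flux}
There exist $\beta\in\Gamma(\cW)$ and an $\End(E)$-valued form $\gamma$ with components of odd degree at least three, such that $|\beta|+|d\beta|+|\gamma|\le C\eps$ and
$$D\psi_0=c(\gamma)\psi_0,\qquad\nabla_i\psi_0=H_i(\beta)\psi_0-c_i\,c(\gamma)\psi_0 .$$
\end{lemma}

\begin{proof}
In case (S), take $\beta=\gamma=0$. Consider case (K). The odd forms of degree at least $m$ span $\Hom(S^+,S^-)$, so we can solve the first equation for $\gamma$. By Lemma \ref{onto}, we can solve $H_i(\beta)\psi_0=\nabla_i\psi_0+c_iD\psi_0$. Both equations are algebraic. Applying fixed smooth right inverses gives the bounds.
\end{proof}

Now let $\bar g$ satisfy \eqref{competitor}. Let $b$ be the positive $g$-symmetric endomorphism with $\bar g(b\,\cdot,b\,\cdot)=g$. Then $b$ is admissible, and
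\begin{equation}\label{volume}
d\bar v=dv+\delta\,d\bar v .
\end{equation}
We use $b$ to identify the spinor bundles of $g$ and $\bar g$, and we keep the connection on $E$. Let $\bar\nabla$ and $\bar D$ be the resulting operators, where $\bar\nabla_i$ is the derivative in direction $be_i$. In the frame $be_i$, a form $\beta$ has the components that $b^*\beta$ has in the frame $e_i$. So \eqref{BLW} and \eqref{Stokes} hold for $\bar g$ with $b^*F$, $b^*\beta$ and $b^*d\beta$ in place of $F$, $\beta$ and $d\beta$. Put
$$\Phi(b)=c(b^*\gamma),\qquad B_i(b)=H_i(b^*\beta)-c_i\Phi(b),\qquad\tilde\nabla_i=\bar\nabla_i-B_i(b),$$
$$Z(b)=\frac\kappa4+c(b^*F)+\Phi(b)^*\Phi(b)-G(b^*d\beta)-\sum_iB_i(b)^*B_i(b).$$
Note that no derivatives of $b$ occur in $Z(b)$. We decompose a spinor $\psi\in\Sigma^+$ orthogonally over $\R$ as
$$\psi=z+\psi^\perp,\qquad z=z_0\psi_0+z'\in\cP,\qquad z_0\in\R,\quad\langle z',\psi_0\rangle=0 .$$

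\begin{proposition}\label{identity}
For all $\psi\in\Gamma(\Sigma^+)$,
\begin{equation}\label{newBLW}
\int_M\bigl|(\bar D-\Phi(b))\psi\bigr|^2d\bar v=\int_M\Bigl(|\tilde\nabla\psi|^2+\frac{\bar\kappa-\kappa}4|\psi|^2+\langle Z(b)\psi,\psi\rangle\Bigr)d\bar v .
\end{equation}
If $\eps$ is small, then pointwise
\begin{equation}\label{Zbound}
\langle Z(b)\psi,\psi\rangle\ge c_0\bigl(\delta|\psi|^2+|\psi^\perp|^2\bigr)-C\eps\,|z'|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Expand the left side of \eqref{newBLW}, and apply \eqref{BLW} to $|\bar D\psi|^2$. The mixed term is $2\sum_i\langle\bar\nabla_i\psi,c_i\Phi(b)\psi\rangle$. After subtracting \eqref{Stokes}, the terms of first order add up to $-2\sum_i\langle\bar\nabla_i\psi,B_i(b)\psi\rangle$. Completing the square gives \eqref{newBLW}.

This identity holds in particular for $\bar g=g$. By Lemma \ref{flux}, both $D-\Phi(1)$ and $\nabla-B(1)$ annihilate $\psi_0$. Polarizing \eqref{newBLW}, we get $\int\langle Z(1)\psi_0,\varphi\rangle\,dv=0$ for all $\varphi$. Hence $Z(1)\psi_0=0$.

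Put $\Delta(b)=Z(b)-Z_0(b)$. Then $\Delta(1)$ is symmetric, $\Delta(1)\psi_0=0$ and $|\Delta(1)|\le C\eps$. The forms $F-F_0$, $\gamma$, $\beta$ and $d\beta$ have size at most $C\eps$ and degree at least two. So \eqref{forms} gives $|\Delta(b)-\Delta(1)|\le C\eps\delta$. Therefore
$$\langle\Delta(b)\psi,\psi\rangle\ge-C\eps\bigl(\delta|\psi|^2+|\psi^\perp|^2+|z'|^2\bigr),$$
and \eqref{Zbound} follows from Proposition \ref{model}.
\end{proof}

\section{A Poincar\'e Inequality and Area-Rigidity}\label{secPoincare}

It remains to control the last term in \eqref{Zbound}. We show that for every solution of the modified Dirac equation, the product $zz$ is almost constant. We then use the index theorem to select a solution for which this constant points in the direction of $\psi_0\psi_0$. None of our constants depend on $\bar g$.

Let $\mathcal H\subset\Gamma(\Sigma^+)$ be the kernel of $\bar D-\Phi(b)$. This operator is elliptic, so \eqref{index} gives
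\begin{equation}\label{dimH}
\dim_\R\mathcal H\ge k:=\dim_\R\cP .
\end{equation}
For $\psi\in\mathcal H$, we regard $z$ as a map from $M$ to the Euclidean space $\cP$. We regard $X=zz$ as the symmetric endomorphism $u\mapsto\langle z,u\rangle z$ of $\cP$, and we write $X_0=\psi_0\psi_0$. Let $q=q(\psi)$ be the mean value of $X$ with respect to $dv_0$. Finally, put
$$\cE=\int_M\bigl(|\tilde\nabla\psi|^2+\delta|\psi|^2+|\psi^\perp|^2\bigr)d\bar v,\qquad t=\int_M|z'|^2dv .$$
By \eqref{volume}, we have $\int|z'|^2d\bar v\le t+\cE$. Since $\bar\kappa\ge\kappa$, Proposition \ref{identity} implies for small $\eps$ that
\begin{equation}\label{energy}
\cE\le C\eps\,t .
\end{equation}
We call $\psi$ \emph{normalized} if $1$ is a median of $|\psi|$ with respect to $dv$.

\begin{lemma}\label{scalar}
Every non-zero $\psi\in\mathcal H$ has a normalized multiple. If $\psi$ is normalized, then
$$\int_{\{|\psi|\ge2\}}|\psi|^2dv\le C\eps\,t,\qquad t\le C,\qquad c_0\le\tr q\le C .$$
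\end{lemma}

\begin{proof}
Since $|\psi_0|=1$, we have $\langle B_i(1)\psi_0,\psi_0\rangle=\langle\nabla_i\psi_0,\psi_0\rangle=0$. Together with \eqref{forms}, this gives
$$|\langle B_i(b)\psi,\psi\rangle|\le C\eps\,|\psi|\bigl(\delta|\psi|+|\psi^\perp|+|z'|\bigr).$$
Hence the Lipschitz function $|\psi|$ satisfies $\int\bigl|d|\psi|\bigr|^2_{\bar g}\,d\bar v\le C\eps t$, by \eqref{energy}.

Any product of $n-1$ eigenvalues of $b$ is at most one. Therefore every Lipschitz function $\phi$ satisfies
$$|d\phi|_g\,dv\le|d\phi|_{\bar g}\,d\bar v .$$
Let $a$ be a median of $|\psi|$, and take $\phi=(|\psi|-a)_+^2$. This function vanishes on at least half of the volume. The $L^1$-Poincar\'e inequality of $g$ and the Cauchy-Schwarz inequality give
$$\int\phi\,dv\le C\int|d\phi|_{\bar g}\,d\bar v\le C\Bigl(\int\phi\,dv+\cE\Bigr)^{1/2}(\eps t)^{1/2},$$
where we used \eqref{volume}. Thus $\int\phi\,dv\le C\eps t$.

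If $a=0$, this reads $\int|\psi|^2dv\le C\eps\int|\psi|^2dv$, so $\psi=0$. If $a=1$, it gives the first estimate. Then $t\le\int|\psi|^2dv\le C+C\eps t$, so $t$ and $\tr q$ are bounded. The lower bound for $\tr q$ follows because $|\psi|\ge1$ on half of the volume and $\int|\psi^\perp|^2dv\le C\eps$.
\end{proof}

\begin{proposition}\label{poincare}
Let $\psi\in\mathcal H$ be normalized, and put $y=\int_{\{|\psi|<2\}}|X-X_0|^2dv$. Then
$$\int_M\min\bigl(1,|X-q|^2\bigr)\,dv\le C(\eps t+\eps^2y)\le C\eps .$$
\end{proposition}

\begin{proof}
For a test form $\tau\in\Gamma(\cW)$, define an expression $\ell(\cdot,\tau)$ that is linear on $\Sym^2_\R\cP$ by
$$\ell(uu,\tau)=\langle G(d\tau)u,u\rangle+2\sum_i\langle H_i(\tau)u,B_i(1)u\rangle .$$
Write $|\tau|_1=|\tau|+|\nabla\tau|$ and $Y=X-X_0$. We make three observations.

First, apply \eqref{Stokes} to $\tau$, $\psi$ and $\bar g$. In the integrand, replace $\bar\nabla\psi$ by $B(b)\psi$, then $b$ by $1$, then $\psi$ by $z$, and finally $d\bar v$ by $dv$. The result is $\ell(X,\tau)\,dv$. By \eqref{forms} and \eqref{volume}, the total error is at most $C|\tau|_1\,r\,d\bar v$, where
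$$r=|\psi|\bigl(|\tilde\nabla\psi|+\delta|\psi|+|\psi^\perp|\bigr).$$
Second, \eqref{Stokes} for $\tau$, $\psi_0$ and $g$ says that $\int\ell(X_0,\tau)\,dv=0$. Third, $\ell(Y,\tau)\,dv$ differs by at most $C\eps|\tau|_1|Y|\,dv$ from the form $d\tau\wedge\sigma(Y)$, taken with respect to $g_0$.

At each point, all these errors are linear in $\tau$ and $\nabla\tau$. Hence, in the sense of distributions,
$$LY=\nabla_0^*f+f'\qquad\text{with}\qquad|f|+|f'|\le C\Bigl(\eps|Y|+\frac r{1-\delta}\Bigr).$$

We split the right side into an $L^2$-part and an $L^1$-part. On the set where $|\psi|<2$ and $\delta<\frac12$, the square integral of $r/(1-\delta)$ is at most $C\cE$. On the complement $\Omega$ of this set, we have
$$\int_\Omega\frac r{1-\delta}\,dv=\int_\Omega r\,d\bar v\le C\Bigl(\cE+\int_\Omega|\psi|^2d\bar v\Bigr)\le C\eps t ,$$
by \eqref{volume}, \eqref{energy} and Lemma \ref{scalar}. On $\{|\psi|<2\}$, the square integral of $\eps|Y|$ is $\eps^2y$. On $\{|\psi|\ge2\}$, its integral is at most $C\eps t$ by Lemma \ref{scalar}. So $(f,f')=f_1+f_2$ with
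$$\|f_1\|_{L^1}+\|f_2\|^2_{L^2}\le C(\eps t+\eps^2y).$$

By Lemma \ref{elliptic}, $L^*L$ is elliptic, and its kernel consists of the constants. Applying its Green operator, we get $X-q=Tf_1+Tf_2$ for a fixed pseudodifferential operator $T$ of order zero on $(M,g_0)$. Such an operator is bounded on $L^2$ and of weak type $(1,1)$ (\cite{Ta}, chapter 13, section 5). Thus $\|Tf_2\|^2_{L^2}\le C\|f_2\|_{L^2}^2$ and
$$\int\min(1,|Tf_1|^2)\,dv=\int_0^12s\,\operatorname{vol}\{|Tf_1|>s\}\,ds\le C\|f_1\|_{L^1}.$$
This proves the first inequality. The second follows because $t$ and $y$ are bounded.
\end{proof}

\begin{lemma}\label{select}
There is a normalized $\psi\in\mathcal H$ such that $q\psi_0=\lambda\psi_0$ with $\lambda\ge c_0$.
\end{lemma}

\begin{proof}
By \eqref{dimH}, we can choose a real subspace $\mathcal H'\subset\mathcal H$ of dimension $k$. By Lemma \ref{scalar}, $\tr q$ is a positive definite quadratic form on $\mathcal H'$. Let $\psi_1,\dots,\psi_k$ be an orthonormal basis. By Lemma \ref{scalar} again, each of the spinors $\psi_i$ and $\psi_i+\psi_j$ is normalized by a factor between $c_0$ and $C$. Proposition \ref{poincare} and Chebyshev's inequality therefore give a point $x\in M$ at which $|X(x)-q|\le C\sqrt\eps$ for all these spinors at once.

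Let $\ev\colon\mathcal H'\to\cP$ be the linear map $\psi\mapsto z(x)$. Since $X(x)$ and $q$ are quadratic in $\psi$, we have
$$\bigl|q(\psi)-\ev(\psi)\ev(\psi)\bigr|\le C\sqrt\eps\,\tr q(\psi)\qquad\text{for all }\psi\in\mathcal H'.$$
Taking traces, we see that $\ev$ is almost isometric, hence invertible.

For $u$ in the closed unit ball of $\psi_0^\perp\subset\cP$, put $\psi_u=\ev^{-1}(\psi_0+u)$. Then $q(\psi_u)\psi_0=\psi_0+u+O(\sqrt\eps)$. By Brouwer's fixed point theorem, the component of this vector orthogonal to $\psi_0$ vanishes for some $u$. For this $u$, we have $q(\psi_u)\psi_0=(1+O(\sqrt\eps))\psi_0$ and $\tr q(\psi_u)\le C$. The normalized multiple of $\psi_u$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmK} and \ref{thmS}]
Let $\psi$ be as in Lemma \ref{select}, and put $\rho^2=\eps t+\eps^2y\le C\eps$. By Proposition \ref{poincare} and \eqref{energy}, there are points $x_+$ and $x_-$ with $|\psi(x_+)|\ge1\ge|\psi(x_-)|$ at which
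$$|X-q|+|\psi^\perp|\le C\rho .$$
Taking traces at both points gives $|\tr q-1|\le C\rho$. At $x_+$, we have $X\psi_0=z_0^2\psi_0+z_0z'$. Comparing with $q\psi_0=\lambda\psi_0$, we find that $z_0^2\ge c_0$ and $|z'|\le C\rho$ there. Altogether,
$$|q-X_0|\le C\rho .$$

Proposition \ref{poincare} now gives $\int\min(1,|X-X_0|^2)\,dv\le C\rho^2$. Since $X$ is bounded on $\{|\psi|<2\}$, it follows that $y\le C(\eps t+\eps^2y)$. Hence $y\le C\eps t$ for small $\eps$. On $\{|\psi|<2\}$, we also have $|z'|\le C|X-X_0|$, because $X-X_0$ has the components $z_0^2-1$ and $z_0z'$. With Lemma \ref{scalar}, we conclude that
$$t\le Cy+C\eps t\le C\eps t .$$

So $t=0$ if $\eps$ is small, and then $\cE=0$ by \eqref{energy}. In particular, $\psi$ is parallel for the real linear connection $\tilde\nabla$, so it vanishes nowhere. Since $\delta|\psi|^2=0$, we get $\delta=0$ on all of $M$. By Lemma \ref{linalg}, $b=1$, and $\bar g=g$.
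\end{proof}

\begin{remark}\label{remdim}
The test forms in $\cW$ have degree at least two, so they see $\sigma_p$ only for $p\le n-3$. This includes the middle degree precisely if $n\ge6$. In dimension four, Lemmas \ref{onto} and \ref{elliptic} would need one-forms, and \eqref{forms} fails for these.
\end{remark}

\section{Area-Rigidity for Maps}

The argument of section \ref{secPoincare} regards $z$ as a function on $M$, so it does not apply to maps with several sheets. We now show that it is not needed for symmetric spaces without Hermitian factors. The idea is to twist with a smaller bundle, for which $\cP$ is a complex line, and to use only complex linear corrections.

Let $(M,g_0)$ be as in Theorem \ref{thmN}. By a result of Parthasarathy (\cite{P}, section 2), the spinor module $S$ is a sum of pairwise inequivalent irreducible representations of the holonomy algebra. Let $V$ be one of them, and orient $M$ so that $V\subset S^+$. We now take $E=V^*$, and we let $\psi_0$ be the inclusion of $V$, scaled to unit length. By Schur's lemma, $\cP=\C\psi_0$. The new bundle $\Sigma$ is a parallel subbundle of the one in case (S), so Proposition \ref{model} remains valid. As before, we transport all objects from $g_0$ to $g$.

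\begin{lemma}\label{fluxN}
After changing the connection on $E$ by a one-form of $C^1$-norm at most $C\eps$, Lemma \ref{flux} holds with a form $\beta$ that pairs only with $\sigma^h$.
\end{lemma}

\begin{proof}
We find $\gamma$ as in Lemma \ref{flux}, once the connection is fixed. It remains to solve $H_i(\beta)\psi_0=\nu_i$, where
$$\nu_i=\nabla_i\psi_0+c_iD\psi_0=\sum_{j\ne i}c_ic_j\nabla_j\psi_0 .$$
Let us also admit components of $\beta$ of degree one, which pair with $\sigma^h_{n-2}$. By Hodge duality, these contribute $\sum_{j\ne i}c_ic_j\otimes\alpha(e_j)$ to $H_i$, where $\alpha$ is a one-form with values in $\mathfrak u(E)$. Such a term is removed by replacing $\nabla^E$ with $\nabla^E-\alpha$. So it suffices to show that $\nu$ lies in the image of the extended map $\beta\mapsto H(\beta)\psi_0$, which has constant rank.

Let $\eta$ be orthogonal to this image. Then \eqref{closed} holds for $\sigma^h$ in all degrees, so $\Theta^h=0$ in \eqref{Theta}. For $s$ complex orthogonal to $\psi_0$, the vector with components $\overline{(\eta_i,s)}$ therefore annihilates $V$. The annihilator of $V$ is an invariant isotropic subspace of $T_xM\otimes\C$. It is zero, because the complexified tangent spaces of the de Rham factors are irreducible and pairwise inequivalent. Hence $\eta_i=\xi_i\psi_0$, and $\Theta^h=0$ shows that the $\xi_i$ are imaginary.

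Thus we only have to check that $\operatorname{Im}(\nu_i,\psi_0)=0$. Up to a constant factor, this one-form is the divergence of the two-form with components $(c_ic_j\psi_0,\psi_0)$, $i\neq j$. The latter is the transport of a $g_0$-parallel two-form. It vanishes because $M$ has no Hermitian factor.
\end{proof}

With these choices, $Z(b)$ is complex linear. So $\Delta(1)$ annihilates all of $\cP=\C\psi_0$, and the proof of Proposition \ref{identity} gives
\begin{equation}\label{ZboundN}
\langle Z(b)\psi,\psi\rangle\ge c_0\bigl(\delta|\psi|^2+|\psi^\perp|^2\bigr).
\end{equation}
We take $\eps$ so small that this holds for each of the finitely many summands $V$.

\begin{proof}[Proof of Theorem \ref{thmN}]
Since $f$ is a spin map, the bundles $S_N\otimes f^*V^*$ exist on $N$. The Chern character of $S^+-S^-$ is the Euler class of $M$, up to sign. By the index theorem, a signed sum of the indices of the corresponding Dirac operators equals $\chi(M)\deg f\ne0$. Choose a summand $V$ with non-zero index, and orient $N$ so that this index is positive. Then there is a non-zero section $\psi$ of $S_N^+\otimes f^*E$ with
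$$\bigl(\bar D-c(f^*\gamma)\bigr)\psi=0 .$$

The proof of \eqref{newBLW} applies on $N$ with the forms $f^*\beta$ and $f^*\gamma$, and with $\kappa\circ f$ in place of $\kappa$. To estimate its zero order term at a point $x\in N$, choose a linear isometry $U\colon T_{f(x)}M\to T_xN$ such that $b=df\circ U$ is symmetric and non-negative. Then $b$ is admissible.

If $U$ preserves the orientation, it identifies this term with $Z(b)$, and \eqref{ZboundN} applies. If $U$ reverses the orientation, it identifies $S_N^+\otimes f^*E$ with $\Sigma^-$. Then the term differs from $Z_0(b)|_{\Sigma^-}$ by at most $C\eps$. Since $\cP\subset\Sigma^+$, Proposition \ref{model} shows that it is bounded below by $c_0$. In either case, it is at least $c_0\delta$.

It follows that $\tilde\nabla\psi=0$ and $\delta|\psi|^2=0$. So $\delta=0$ everywhere, and $f$ is a local isometry by Lemma \ref{linalg}. Because $N$ is compact and connected and $M$ is simply connected, $f$ is an isometry.
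\end{proof}

\end{document}
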